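\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\sym}{sym}

\title{The exact energy and shape of a minimal ridge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a thin elastic sheet held by a frame that folds it along finitely many disjoint chords. We find the leading term of the minimum energy as the thickness $h$ tends to zero, in F\"oppl--von K\'arm\'an theory and in a geometrically nonlinear plate theory with finite fold angles. A crease of length $l$ contributes $(4\pi^2l)^{1/3}h^{5/3}$ times the minimum of a variational problem for a single curve. For these frames, this proves the limit formula conjectured by Venkataramani. We also show that minimizers converge, after rescaling, to a unique self-similar ridge whose width and sag follow a cycloid.
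\end{abstract}

\maketitle

\section{Introduction}

A thin sheet that is made to turn through an angle between two sharp points forms a narrow ridge. Scaling arguments \cite{WL,science} and a formal boundary layer analysis \cite{Lob} predict that a ridge of length $l$ and small half-angle $\alpha$, in a sheet of thickness $h$, has energy of order $\alpha^{7/3}h^{5/3}l^{1/3}$ per unit thickness. They also predict that its bending energy is five times its stretching energy \cite{LW}.

Venkataramani \cite{V1,V2} proved this scaling law for the \emph{minimal ridge}, a strip held by a bent frame, in F\"oppl--von K\'arm\'an (FvK) theory. Conti and Maggi \cite{CM} proved the $h^{5/3}$ law for a single fold in nonlinear elasticity, and a general upper bound for folded sheets. Gladbach and Olbermann \cite{GO} treated convex ridges between disclinations, up to logarithmic factors. See \cite{CD} for a recent account of related results. This work determines neither the constant in the ridge energy nor the shape of the ridge. In \cite{V2} it is conjectured that the energy divided by $h^{5/3}$ has a $\Gamma$--limit of the form $C\sum\alpha_j^{7/3}l_j^{1/3}$. That paper also leaves open the pointwise behavior of the width and the sag of a minimizer.

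We answer these questions for creases whose ends are held by the frame. In the geometrically nonlinear theory we prove that
\[
\lim_{h\to0}h^{-5/3}\inf E_h=\sum_j(4\pi^2l_j)^{1/3}J(\alpha_j),
\]
where
\[
J(\alpha)=\min\int_\R|c''|^2+\tfrac14\bigl(|c|^2-t^2\bigr)^2\,dt ,
\]
and the minimum is over unit speed plane curves $c(t)$ asymptotic to the wedge $(t\cos\alpha,|t|\sin\alpha)$. The formula holds for all angles $\alpha_j\in(0,\pi/2)$. In FvK theory it holds with $J_0\alpha^{7/3}$ in place of $J(\alpha)$, for a universal constant $J_0$. In both theories, the cross sections of minimizers converge to dilates of a single curve. The dilation factor solves $\lambda''=-\lambda^{-2}$, so its graph is a stretched cycloid.

The upper bound uses the self-similar test functions of \cite{V2}. As far as we recall, a separated ansatz of this type also appears in the formal analysis of \cite{Lob}, and we claim no novelty for it. Our contribution is the proof that no other configuration does better, although the energy is not convex. We test the strain against an explicit stress field. This use of duality is familiar from work on wrinkling \cite{BK,Tob}, but here the stress is not everywhere tensile, and its compressive part must be controlled by the bending energy. The cycloid reduces this to the positivity of one ordinary differential operator of fourth order. We deduce that positivity from a monotonicity property of the optimal curve.

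In Sec.~\ref{sec:setup} we set up the problem and state the limit formula. Sec.~\ref{sec:profile} treats the problem for the curve. The lower and upper bounds are proved in Secs.~\ref{sec:lower} and~\ref{sec:upper}. In Sec.~\ref{sec:structure} we determine the shape of minimizers, and Sec.~\ref{sec:discussion} discusses what remains open.

\section{The variational problem}\label{sec:setup}

\subsection{The elastic energy}

The sheet is a bounded convex open set $\Omega\subset\R^2$. We treat two models together. In the geometrically nonlinear model (NL), used for instance in \cite{BKN,MO}, a configuration is a map $\phi\in H^2(\Omega;\R^3)$, and
\[
\gamma=\tfrac12(\nabla\phi^T\nabla\phi-\mathrm{Id}),\qquad
E_h(\phi)=\int_\Omega|\gamma|^2+h^2|\nabla^2\phi|^2 .
\]
In the FvK model, $\phi=(U,w)\in H^1(\Omega;\R^2)\times H^2(\Omega)$, and
\[
\gamma=\sym\nabla U+\tfrac12\nabla w\otimes\nabla w,\qquad
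E_h(\phi)=\int_\Omega|\gamma|^2+h^2|\nabla^2w|^2 .
\]
The latter is the energy of \cite{V2}, written in one Cartesian frame, with $h^2=\sigma^2/2$.

\subsection{Boundary conditions}

Let $\phi_0$ be a continuous, piecewise affine configuration with $\gamma=0$. We assume that $\nabla\phi_0$ jumps across finitely many \emph{creases}. These are open segments in $\Omega$ with disjoint closures, whose endpoints (the \emph{tips}) lie on $\partial\Omega$. Using the invariances of the energy, we may assume that a given crease is $(0,l)\times\{0\}$, and that near it
\begin{align*}
\phi_0&=(x,\ y\cos\alpha,\ |y|\sin\alpha), &&0<\alpha<\pi/2, &&\text{(NL)}\\
\phi_0&=(0,\ -\tfrac12\alpha^2y,\ \alpha|y|), &&\alpha>0. &&\text{(FvK)}
\end{align*}
We write $l_j,\alpha_j$ for the length and half-angle of the $j$th crease. We extend $\phi_0$ to a neighborhood of $\overline\Omega$ by prolonging the creases.

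The frame is the fold, rounded on the scale of the thickness. Let $\rho_h$ be a standard radial mollifier at scale $h$, and let $d_h$ be $h$ plus the distance to the nearest tip. Let $\beta_h$ be any $C^2$ maps on a fixed neighborhood of $\overline\Omega$ such that
\begin{equation}\label{eq:beta}
|\beta_h|+d_h|\nabla\beta_h|+d_h^2|\nabla^2\beta_h|\le Ch .
\end{equation}
The admissible class is
\[
\mathcal A_h=\{\phi:\ \phi=\phi_0*\rho_h+\beta_h\ \text{ on }\partial\Omega\}.
\]
Our results also hold if the gradient is prescribed as well, because our test functions equal $\phi_0*\rho_h+\beta_h$ near $\partial\Omega$.

\begin{remark}
On a rectangle, this covers the smooth compatible frames of \cite{V2} with corners of size proportional to $h$, including those with an asymptotic shift. On the sides $x=0$ and $x=l$, such a frame differs from $\phi_0*\rho_h$ by $h\beta^0(y/h)$ and $h\beta^1(y/h)$. Here $\beta^0,\beta^1$ agree and are locally constant outside a compact set. For small $a>0$ one takes
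\[
\beta_h=h\Bigl(1-\frac xl\Bigr)\beta^0\Bigl(\frac y{\sqrt{h^2+a x^2}}\Bigr)+\frac{hx}l\,\beta^1\Bigl(\frac y{\sqrt{h^2+a(l-x)^2}}\Bigr).
\]
\end{remark}

\subsection{Rescalings}

Near a given crease we put $y=\e Y$ and define $(u,v,r)$ by
\begin{align*}
\e&=h^{1/3}, &\phi&=(x+\e^2u,\ \e r_1,\ \e r_2),\quad r_3=\e u,\quad v=0, &&\text{(NL)}\\
\e&=(h/\alpha)^{1/3}, &\phi&=\bigl(\alpha^2\e^2u,\ \alpha^2\e(v-Y/2),\ \alpha\e r\bigr). &&\text{(FvK)}
\end{align*}
Thus $r$ has three components in NL and one in FvK. The energy of a region is $h^{5/3}I$ in NL and $\alpha^{7/3}h^{5/3}I$ in FvK. In both cases
\begin{equation}\label{eq:I}
I=\iint|g|_\e^2+|r_{YY}|^2+2\e^2|r_{xY}|^2+\e^4|r_{xx}|^2\,dx\,dY,
\end{equation}
where, with $\nabla=(\partial_x,\partial_Y)$ and $e_2=(0,1)$,
\begin{gather*}
g=\sym\nabla(u,v)+\tfrac12\bigl(\nabla r^T\nabla r-e_2\otimes e_2\bigr),\\
|g|_\e^2=g_{11}^2+2\e^{-2}g_{12}^2+\e^{-4}g_{22}^2 .
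\end{gather*}
The fold $\phi_0$ becomes $(u,v,r)=(0,0,c_0(Y))$, where $c_0(t)=t\tau^\pm$ for $\pm t>0$. Here $\tau^\pm=(\cos\alpha,\pm\sin\alpha)$ in NL and $\tau^\pm=\pm1$ in FvK. We write $\tau=\tau^+$, and we append zero components to vectors when needed.

\subsection{Profiles and the cycloid}

A \emph{profile} is a map $c\in H^2_{\rm loc}(\R)$ with $c-c_0\to0$ at $\pm\infty$ and with the following properties.
\begin{itemize}
\item In NL, $c=(c_1,z)$ with $c_1$ odd and $z$ even, $|c'|=1$, and $c'(0)=(1,0)$.
\item In FvK, $c=z$ is scalar and even, and $\int_0^\infty(|c'|^2-1)\,dt=0$.
\end{itemize}
We call $z$ the height of the profile. Define
\begin{gather}
V(t)=\tfrac12\int_0^t(1-|c'|^2),\qquad G=tV+\tfrac12(|c|^2-t^2),\label{eq:G}\\
B=\int_\R|c''|^2,\qquad S=\int_\R G^2,\qquad J=\inf(B+S),\notag
\end{gather}
with the infimum over all profiles. In NL we have $V=0$, and we write $J=J(\alpha)$. In FvK, $J$ is a universal constant $J_0$.

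Finally, define $\lambda$ on $[0,l]$ by
\begin{equation}\label{eq:cycloid}
x=\frac l{2\pi}(s-\sin s),\qquad \lambda=\Bigl(\frac l{2\pi}\Bigr)^{2/3}(1-\cos s),\qquad 0\le s\le2\pi .
\end{equation}
Then $\lambda''=-\lambda^{-2}$, $\lambda\sim(9x^2/2)^{1/3}$ as $x\to0$, and $\int_0^l dx/\lambda=(4\pi^2l)^{1/3}$.

\begin{theorem}\label{thm:main}
The numbers $J(\alpha)$ and $J_0$ are positive and finite, and
\[
\lim_{h\to0}h^{-5/3}\inf_{\mathcal A_h}E_h=
\begin{cases}
(4\pi^2)^{1/3}\sum_jJ(\alpha_j)\,l_j^{1/3}&\text{in NL},\\[2pt]
(4\pi^2)^{1/3}J_0\sum_j\alpha_j^{7/3}l_j^{1/3}&\text{in FvK}.
\end{cases}
\]
\end{theorem}

This follows from Lemma~\ref{lem:profile} and Theorems~\ref{thm:lower} and~\ref{thm:upper}. The test functions converge uniformly to $\phi_0$, so the right side is also the value at $\phi_0$ of the $\Gamma$--limit of $h^{-5/3}E_h$ restricted to $\mathcal A_h$.

\section{Existence and stability of the optimal profile}\label{sec:profile}

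For a scalar or vector function $\psi$ on $[0,\infty)$, put
\[
\Gamma[\psi](t)=\frac12|\psi(t)|^2+\frac t2\int_t^\infty|\psi'|^2,\qquad
\|\psi\|_X=\|\psi''\|_{L^2}+\|\Gamma[\psi]\|_{L^2}^{1/2}.
\]
Let $X$ be the space of $\psi\in H^2_{\rm loc}([0,\infty))$ for which this norm is finite. Let $\chi_R(t)=\chi_1(t/R)$ be a smooth cutoff that equals $1$ near $[0,R]$ and vanishes beyond $2R$.

\begin{lemma}\label{lem:X}
If $\psi\in X$, then $\psi$ and $\psi'$ tend to zero at infinity, and
\begin{gather}
\|\psi\|_{L^\infty}+\|\psi'\|_{L^\infty}+\|\psi'\|_{L^2}\le C\|\psi\|_X,\notag\\
\int_R^\infty|\psi'|^2\le CR^{-3/2}\|\Gamma[\psi]\|_{L^2(R/2,R)}.\label{eq:tail}
\end{gather}
Moreover $\chi_R\psi\to\psi$ in $X$. Hence $C_c^\infty([0,\infty))$ is dense in $X$, and the approximation can preserve the condition $\psi'(0)=0$.
\end{lemma}

\begin{proof}
On $(R/2,R)$ we have $\Gamma[\psi]\ge\frac R4\int_R^\infty|\psi'|^2$, which gives \eqref{eq:tail}. The other bounds and the decay follow from \eqref{eq:tail}, $\psi\in L^4$ and $\psi''\in L^2$. Next,
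\[
\Gamma[(1-\chi_R)\psi]\le C\,1_{\{t>R\}}\Gamma[\psi]+Ct\,1_{\{t<2R\}}\Bigl(\int_R^\infty|\psi'|^2+R^{-2}\int_R^{2R}|\psi|^2\Bigr).
\]
The bracket is $o(R^{-3/2})$, so the right side tends to zero in $L^2$. So does $((1-\chi_R)\psi)''$.
\end{proof}

Let $c$ be a profile, and let $b=c-c_0$ on $[0,\infty)$. In both models,
\[
V(t)=\tfrac12\int_t^\infty(|c'|^2-1)=\tfrac12\int_t^\infty|b'|^2-\tau\cdot b(t).
\]
Therefore
\begin{equation}\label{eq:basic}
G=\Gamma[b]\ge0,\qquad \int_0^\infty|b'|^2=2\tau\cdot b(0).
\end{equation}
In particular, $B+S$ is finite exactly when $b\in X$. Since $b'(0)\ne0$, the second identity shows that \emph{every profile has $z(0)>0$}.

Put $m(t)=\int_0^tsG(s)\,ds$. Fubini's theorem and an integration by parts give
\begin{equation}\label{eq:fubini}
2\int_0^\infty G\,\Gamma[\psi]=\int_0^\infty m|\psi'|^2+G|\psi|^2,\qquad
\int_0^\infty m\psi'+tG\psi=0,
\end{equation}
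the second for $\psi$ of compact support.

In NL we write $c'=(\cos\vartheta,\sin\vartheta)$ with $\vartheta(0)=0$, and $n=(-\sin\vartheta,\cos\vartheta)$. We also put $\tau^\perp=(-\sin\alpha,\cos\alpha)$ and $b=b_\parallel\tau+b_\perp\tau^\perp$. Finally, we set $f=b_\perp/\sin\alpha$ in NL and $f=b$ in FvK.

\begin{lemma}\label{lem:profile}
The infimum $J$ is attained by a profile $c\in C^3(\R)$ that is smooth on $[0,\infty)$. There is an even function $T$, smooth on $[0,\infty)$, such that $F=Tc'-c'''$ satisfies
\begin{equation}\label{eq:EL}
F'=Gc,\qquad F(0)=(p,0)\ \text{ in NL},\qquad F(0)=0\ \text{ in FvK},
\end{equation}
for some $p\in\R$. Moreover:
\begin{enumerate}
\item $T=m-\nu+T_1$, where $\nu$ is a constant and $T_1\in L^1$. In FvK, $T_1=0$.
\item $G=o(t^{-1/2})$ and $T=o(t^{3/2})$ as $t\to\infty$.
\item $z''(0)>0$, $z'>0$ on $(0,\infty)$, and $G>0$ everywhere.
\item $B=5S$.
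\end{enumerate}
\end{lemma}

\begin{proof}
Profiles with $b$ of compact support exist. We let $\vartheta$ overshoot $\alpha$ so that $\int_0^\infty(\cos\vartheta-\cos\alpha)=0$, or we let $z'$ overshoot $1$ in FvK. A minimizing sequence is bounded in $X$, so a subsequence converges weakly in $H^2$ on compact sets. By \eqref{eq:tail} the constraints pass to the limit, and $B+S$ is lower semicontinuous. Thus a minimizer exists. The dilation $ac(\cdot/a)$ has energy $B/a+a^5S$, which gives (4).

In FvK we vary $c$ by $\psi\in C_c^\infty([0,\infty))$ with $\psi'(0)=0$. The derivative of the constraint, $2\int c'\psi'$, does not vanish identically. By \eqref{eq:fubini} there is a multiplier $\nu$ with
\[
\int_0^\infty c''\psi''+(m-\nu)c'\psi'+Gc\psi=0 .
\]
This gives \eqref{eq:EL} and (1).

In NL we vary $\vartheta$ by $\omega\in C_c^\infty(0,\infty)$, keeping $c$ fixed at infinity. The variation of $c$ is $-\int_t^\infty\omega n$. The only remaining constraint is $c_1(0)=0$, and its derivative $\int\omega\sin\vartheta$ does not vanish identically. With $\kappa=\vartheta'$ we obtain
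\[
\kappa'=-F\cdot n,\qquad F=(p,0)+\int_0^tGc .
\]
Put $T=F\cdot c'-\kappa^2$. Then $F=Tc'-c'''$. Since $c\cdot c'=t+G'$, we have $T'=G(t+G')-3\kappa\kappa'$. This is (1), with $T_1=\frac12G^2-\frac32\kappa^2$.

In both models, smoothness follows by bootstrapping. The conditions at $t=0$ make the reflected curve $C^3$.

For (2), note that $(G/t)'=-|b-tb'|^2/(2t^2)\le0$. As $G\in L^2$, this gives $G=o(t^{-1/2})$, and so $m=o(t^{3/2})$. In NL we also have $|\kappa'|\le|F|=O(t^{3/2})$ and $\kappa\in L^2$. Integrating $(\kappa^3)'$ over intervals of length at most one gives $\kappa^3=O(t^{3/2})$. Hence $T_1=O(t)$.

For (3), replace $z$ on $[0,\infty)$ by
\[
\tilde z(t)=z(t)-\int_t^\infty(|z'|-z').
\]
Since $z'$ has a positive limit, this changes $z$ only on a bounded interval. The result is a profile with the same $B$, $V$ and $c_1$. Its height is nondecreasing and positive at $0$, so $0<\tilde z\le z$. By \eqref{eq:G} and \eqref{eq:basic}, $0\le\tilde G\le G$. Minimality forces $\tilde z=z$. Thus $q=z'$ is nonnegative, and by \eqref{eq:EL},
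\begin{equation}\label{eq:super}
-q''+Tq=N,\qquad N(t):=\int_0^tGz>0\quad(t>0).
\end{equation}
At a positive zero of $q$ we would have $q''<0$, which is impossible. If $q'(0)=0$, then $q''(0)=0$ and $q'''(0)=-G(0)z(0)<0$, which is also impossible.

Finally, $f$ solves the linear equation $f''''-(Tf')'+Gf=0$, and $f(0)\ne0$. (In FvK we use $T'=tG$ here.) So $f$ does not vanish on any interval, and $G=\Gamma[b]>0$.
\end{proof}

From now on $c,G,T,B,S$ refer to this minimizer, unless we say otherwise. Define
\begin{align*}
Q(\psi)&=\int_\R|\psi''|^2+T|\psi'|^2+G|\psi|^2,\\
\cL(\Phi)&=\int_\R|\Phi''|^2+T(|\Phi'|^2-1)+G(|\Phi|^2-t^2).
\end{align*}
We know no sign for $T$. The next theorem is the central step of the paper.

\begin{theorem}\label{thm:stable}
Let $\Phi\in H^2_{\rm loc}(\R)$ have at least as many components as $c$, and suppose that $\Phi-c_0$ has compact support. Then
\begin{equation}\label{eq:expand}
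\cL(\Phi)=B+2S+Q(\Phi-c).
\end{equation}
For each $R>0$ there is $a_R>0$, independent of $\Phi$, such that
\begin{equation}\label{eq:coercive}
Q(\Phi-c)\ge a_R\int_{-R}^R|\Phi-c|^2 .
\end{equation}
The minimizing profile is unique.
\end{theorem}

\begin{remark}
No symmetry and no constraint is imposed on $\Phi$.
\end{remark}

\begin{proof}
\emph{Step 1. Expansion about $c$.} Let $Q_+$ be the integral defining $Q$, taken over $(0,\infty)$. By \eqref{eq:fubini},
\[
Q_+(\psi)=\int_0^\infty|\psi''|^2+2G\,\Gamma[\psi]+(T_1-\nu)|\psi'|^2 .
\]
By Lemma~\ref{lem:X}, $Q_+$ is continuous on $X$, and so is
\[
\cL_+(\psi)=Q_+(\psi)+2\nu\,\tau\cdot\psi(0)+2\int_0^\infty T_1\,\tau\cdot\psi' .
\]
If $\psi$ has compact support, \eqref{eq:fubini} shows that $\cL_+(\psi)$ is the contribution of $(0,\infty)$ to $\cL(c_0+\psi)$. If $\tilde c=c_0+\tilde b$ is a profile of finite energy, the terms containing $\nu$ cancel by \eqref{eq:basic}. The terms containing $T_1$ cancel because $T_1(|\tilde c'|^2-1)=0$. Hence
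\begin{equation}\label{eq:value}
2\cL_+(\tilde b)=\tilde B+2\int_\R G\tilde G,\qquad\text{and in particular}\qquad 2\cL_+(b)=B+2S.
\end{equation}
Integrating by parts and using \eqref{eq:EL}, we find
\begin{equation}\label{eq:first}
\tfrac12D\cL_+(b)\psi=-c''(0)\cdot\psi'(0)-F(0)\cdot\psi(0).
\end{equation}
This holds for compactly supported $\psi$, and by density for all $\psi\in X$. The negative half-line gives the same boundary terms with the opposite sign. Since $\Phi-c$ is $C^1$ across $0$, they cancel, and \eqref{eq:expand} follows.

The form $Q$ acts on each component separately, and it splits into even and odd parts. For \eqref{eq:coercive} it therefore suffices to bound $Q_+(\psi)$ for scalar $\psi\in X$ with $\psi'(0)=0$ or with $\psi(0)=0$.

\emph{Step 2. The case $\psi'(0)=0$.} Let $\psi$ be smooth with compact support. By Lemma~\ref{lem:profile}(3), $\psi'/q$ is smooth on $[0,\infty)$. Jacobi's substitution and \eqref{eq:super} give
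\[
\int_0^\infty(\psi'')^2+T(\psi')^2=\int_0^\infty q^2\bigl((\psi'/q)'\bigr)^2+\frac Nq(\psi')^2\ge0 .
\]
By density,
\begin{equation}\label{eq:even}
Q_+(\psi)\ge\int_0^\infty G\psi^2\qquad\text{for all }\psi\in X\text{ with }\psi'(0)=0 .
\end{equation}

\emph{Step 3. The case $\psi(0)=0$.} Put $k=z(0)$ and $\kappa_0=z''(0)$. In NL let $\mu=\cot\alpha$. In FvK let $\mu=1$ and $p=-\nu$. Then $f(0)=\mu k$ and $f'(0)=-1$. Apply \eqref{eq:first} to $\psi\tau^\perp$ in NL, and to $\psi$ in FvK. For every scalar $\psi\in X$ this gives
\begin{equation}\label{eq:f}
Q_+(f,\psi)=-\mu\kappa_0\psi'(0)+p\psi(0),\qquad\text{so}\qquad Q_+(f)=\mu(\kappa_0+pk).
\end{equation}
If $\psi(0)=0$, it follows that
\begin{equation}\label{eq:odd}
Q_+(\psi)=Q_+\bigl(\psi+\psi'(0)f\bigr)+\mu M\psi'(0)^2,\qquad M:=\kappa_0-pk .
\end{equation}
The function $\psi+\psi'(0)f$ has derivative zero at the origin, so \eqref{eq:even} applies to it. Since $G>0$, \eqref{eq:coercive} follows once we know that $M>0$.

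\emph{Step 4. The sign of $M$.} Expanding the identity $\cL_+(0)=0$ about $b$ and using \eqref{eq:first}, we get
\begin{equation}\label{eq:zero}
\cL_+(b)+Q_+(b)=D\cL_+(b)b=
\begin{cases}2\kappa_0\sin\alpha&\text{in NL},\\ 2\kappa_0&\text{in FvK}.\end{cases}
\end{equation}
In FvK, $b=f$, so \eqref{eq:f} gives $M=\cL_+(b)>0$.

In NL, put $\eta=b_\parallel-(1-\cos\alpha)f$. Then $\eta'(0)=0$ and $\eta(0)=k\tan\frac\alpha2$. By \eqref{eq:f},
\begin{align*}
Q_+(b)&=Q_+\bigl(\eta+(1-\cos\alpha)f\bigr)+\sin^2\alpha\;Q_+(f)\\
&=Q_+(\eta)+2(1-\cos\alpha)\bigl[Q_+(f,\eta)+Q_+(f)\bigr]\\
&=Q_+(\eta)+2\tan\tfrac\alpha2\,(pk+\kappa_0\cos\alpha).
\end{align*}
Insert this in \eqref{eq:zero} and use $\sin\alpha=(1+\cos\alpha)\tan\frac\alpha2$. The result is
\[
2M\tan\tfrac\alpha2=\cL_+(b)+Q_+(\eta),
\]
which is positive by \eqref{eq:value} and \eqref{eq:even}.

Finally, for any profile $\tilde c$ of finite energy, Step 1 gives
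\[
\tilde B+\tilde S=J+Q(\tilde c-c)+\int_\R(\tilde G-G)^2 .
\]
Steps 2--4 apply to $\tilde c-c$, and uniqueness follows.
\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Fix a crease and $\ell_0>0$. For any configurations $\phi_h\in\mathcal A_h$, the rescaled energy $I$ of the region $\Omega\cap\{|y|<\ell_0\}$ satisfies
\[
\liminf_{h\to0}I\ge(4\pi^2l)^{1/3}J .
\]
\end{theorem}

For small $\ell_0$, the regions belonging to different creases are disjoint. The lower bound in Theorem~\ref{thm:main} follows by adding their energies.

We may assume that $I$ is bounded. Fix a small $\delta>0$. By convexity we can choose $\ell<\ell_0/3$ so small that $\overline\Omega\cap\{|y|\le3\ell\}$ meets no other crease, lies in $\{-\delta/8<x<l+\delta/8\}$, and contains $[\delta,l-\delta]\times[-3\ell,3\ell]$ in its interior relative to the strip. Let
\[
D=(-\delta/4,\ l+\delta/4)\times(-3\ell,3\ell).
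\]
We use the same letter for the rescaled rectangle. Constants may depend on $\delta$ and $\ell$, unless we say otherwise.

We extend $\phi_h$ to $D\setminus\Omega$ by
\[
\phi_0+\chi'\beta_h+\chi''(\phi_0*\rho_h-\phi_0).
\]
Here $\chi'(x)$ is a fixed cutoff that equals $1$ on $[-\delta/8,l+\delta/8]$ and vanishes at the ends of $D$. The cutoff $\chi''$ equals $1$ within distance $Kh$ of the two tips and vanishes beyond $2Kh$. For large $K$ the traces agree on $\partial\Omega$. The strain of the extension is $O(h/d_h)$, so its stretching energy is $O(h^2\log\frac1h)=o(h^{5/3})$. The extended map equals the fold on the two vertical sides of $D$.

Let $\theta(x)$ be the indicator function of $(\delta,l-\delta)$. In this section $\lambda$ denotes the cycloid \eqref{eq:cycloid} on $[\delta,l-\delta]$, continued by its tangent lines outside that interval. Thus
\[
\lambda''=-\theta\lambda^{-2}.
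\]
For small $\delta$, $\lambda$ is comparable to $\delta^{2/3}$ on the two end intervals of $D$. With $t=Y/\lambda(x)$, we define the stress
\begin{equation}\label{eq:stress}
\Sigma=\frac{G(t)}\lambda\,\xi\otimes\xi+\frac{\theta\,T(t)}{\lambda^2}\,e_2\otimes e_2,\qquad \xi=(1,\lambda't).
\end{equation}

\begin{lemma}\label{lem:identity}
Let $(u,v,r)\in H^1(D)$ equal the fold on the vertical sides of $D$ and for $\e|Y|\ge2\ell$. Assume that $r_{YY}$ is square integrable where $\theta=1$, and that $v=0$ in NL. Continue these functions by the fold to all $Y$, and put $\Phi(x,t)=r(x,\lambda t)/\lambda$. Then
\[
\iint_D2\Sigma:g+\theta|r_{YY}|^2\,dx\,dY
=\iint\lambda^2G|\Phi_x|^2\,dx\,dt+\int_\delta^{l-\delta}\cL(\Phi(x,\cdot))\,\frac{dx}\lambda .
\]
\end{lemma}

\begin{proof}
We use the coordinates $(x,t)$. Then $dx\,dY=\lambda\,dx\,dt$, and the derivative along $\xi$ is $\partial_x$ at fixed $t$. Hence
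\begin{align*}
2\lambda\,\Sigma:g={}&G\bigl[2u_x+2\lambda'tv_x+|(\lambda\Phi)_x|^2-\lambda'^2t^2\bigr]\\
&+\theta\lambda^{-1}T\bigl[2\lambda^{-1}v_t+|\Phi_t|^2-1\bigr].
\end{align*}
The term with $u$ integrates to zero. After integration by parts, the terms with $v$ give $2\iint\theta\lambda^{-2}(tG-T')v$. This vanishes, since $T'=tG$ in FvK and $v=0$ in NL. The equation for $\lambda$ gives
\[
|(\lambda\Phi)_x|^2-\lambda'^2t^2=\lambda^2|\Phi_x|^2+\bigl[\lambda\lambda'(|\Phi|^2-t^2)\bigr]_x+\theta\lambda^{-1}(|\Phi|^2-t^2).
\]
The middle term integrates to zero, because $|\Phi|^2=|c_0|^2=t^2$ on the vertical sides. Finally, $\int|r_{YY}|^2dY=\lambda^{-1}\int|\Phi_{tt}|^2dt$.
\end{proof}

To apply this identity we cut off the configuration in the flat facets. Let $\zeta$ be a fixed smooth function of $y=\e Y$, with $0\le\zeta\le1$, that equals $1$ for $|y|\le\ell$ and $0$ for $|y|\ge2\ell$. Let $Z=D\cap\{\ell\le\e|Y|\le2\ell\}$. Put
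\[
\psi=r-c_0,\qquad(\hat u,\hat v,\hat r)=(\zeta u,\ \zeta v,\ c_0+\zeta\psi),
\]
and let $\hat g$ be the corresponding strain.

\begin{lemma}\label{lem:cutoff}
The differences $\hat g-\zeta g$ and $\hat r_{YY}-\zeta r_{YY}$ are supported in $Z$, and
\[
\iint_Z|\hat g-\zeta g|_\e\le C\e^{-1/2},\qquad \iint_Z\theta\,|\hat r_{YY}-\zeta r_{YY}|^2\to0 .
\]
\end{lemma}

\begin{proof}
On $\{\pm Y>0\}$ we have
\[
g=\sym\nabla A+\tfrac12\nabla\psi^T\nabla\psi,\qquad A=(u,\ v+\tau^\pm\cdot\psi).
\]
Consider the lines through $Z$ with direction $\omega=(1,s/\e)$, where $s=0$ or $s=\ell/(2l+2\delta)$. They join the vertical sides of $D$ without meeting $Y=0$. Along such a line,
\[
g(\omega,\omega)=\partial_\omega(A\cdot\omega)+\tfrac12|\partial_\omega\psi|^2,
\]
and $A$ and $\psi$ vanish at both ends. Hence, on almost every line,
\[
\int|\partial_\omega\psi|^2dx+\sup|\psi|^2+\sup|A\cdot\omega|\le C\int|g|_\e\,dx .
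\]
Since $D$ has area $O(1/\e)$, we have $\iint_D|g|_\e\le C\e^{-1/2}$. Integrating over both families of lines, we obtain
\[
\iint_Z|A_1|+\e^{-1}|A_2|+|\psi|^2+|\psi_x|^2+\e^{-2}|\psi_Y|^2\le C\e^{-1/2}.
\]
Now $\zeta_Y=O(\e)$ and $\zeta_{YY}=O(\e^2)$. So $|\hat g-\zeta g|_\e$ is bounded by a constant times this integrand, and $|\hat r_{YY}-\zeta r_{YY}|^2\le C\e^2|\psi_Y|^2+C\e^4|\psi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The norm dual to $|\cdot|_\e$ is given by $|\Sigma|_*^2=\Sigma_{11}^2+2\e^2\Sigma_{12}^2+\e^4\Sigma_{22}^2$. Completing squares gives
\[
|g|_\e^2\ge2\zeta\,\Sigma:g-|\Sigma|_*^2+(g_{11}-\zeta\Sigma_{11})^2 .
\]
On $D$ we have $|t|\le C/\e$, and on $Z$ we also have $|t|\ge1/(C\e)$. By Lemma~\ref{lem:profile}(2), $\e|\Sigma_{12}|+\e^2|\Sigma_{22}|=o(\e^{1/2})$ uniformly on $D$, and $\Sigma_{11}=o(\e^{1/2})$ uniformly on $Z$. With Lemma~\ref{lem:cutoff}, this gives
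\[
\iint_D|\Sigma|_*^2=S\int_{-\delta/4}^{l+\delta/4}\frac{dx}\lambda+o(1),\qquad
\iint_D\Sigma:(\hat g-\zeta g)=o(1).
\]
The region of $D$ where $\theta=1$ lies in $\Omega$, and the extension has negligible stretching energy. Therefore
\[
I\ge\iint_D\bigl[2\Sigma:\hat g+\theta|\hat r_{YY}|^2+(g_{11}-\zeta\Sigma_{11})^2\bigr]-S\int_{-\delta/4}^{l+\delta/4}\frac{dx}\lambda-o(1).
\]
Apply Lemma~\ref{lem:identity} to $(\hat u,\hat v,\hat r)$, and then \eqref{eq:expand} for almost every $x$. Since $B+2S-S=J$, we obtain
\begin{equation}\label{eq:remainder}
\begin{split}
I\ge{}&(4\pi^2l)^{1/3}J+\int_\delta^{l-\delta}Q(\Phi(x,\cdot)-c)\,\frac{dx}\lambda\\
&+\iint_D\Bigl(g_{11}-\frac{\zeta G}\lambda\Bigr)^2-C_0\delta^{1/3}-o(1),
\end{split}
\end{equation}
where $C_0$ is independent of $\delta$ and $\ell$. Both integrals are nonnegative, the first by Theorem~\ref{thm:stable}. Let $h\to0$, and then $\delta\to0$.
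\end{proof}

\section{Upper bound}\label{sec:upper}

We first truncate the optimal profile.

\begin{lemma}\label{lem:compact}
There are profiles $c_R\in C^3(\R)$ such that $c_R-c_0$ has compact support and $c_R-c_0\to b$ in $X$. Their energies tend to $J$.
\end{lemma}

\begin{proof}
In FvK, take $\chi_Rb+s\omega$, where $\omega\in C_c^\infty(0,\infty)$ is fixed and $\int c'\omega'\ne0$. By Lemma~\ref{lem:X}, some $s=o(1)$ restores the constraint.

In NL we have $b_\parallel'=\sqrt{1-(b_\perp')^2}-1$ for large $t$. Replace $b_\perp$ by $\chi_Rb_\perp$. Change $b_\parallel'$ on $[R,\infty)$ according to this formula, keeping $b_\parallel(\infty)=0$. Let $\Delta$ be the change in $b_\parallel$. For large $R$, on $[R,\infty)$,
\begin{gather*}
|\Delta'|\le\min\bigl\{|((1-\chi_R)b_\perp)'|,\ |b_\perp'|^2+|(\chi_Rb_\perp)'|^2\bigr\},\\
|\Delta''|\le|b_\perp''|+|(\chi_Rb_\perp)''| .
\end{gather*}
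By Lemma~\ref{lem:X}, $|\Delta|=o(\max(t,R)^{-3/2})$ and $\Delta\to0$ in $X$. To restore the condition $c_1(0)=0$, add $s\omega$ to $\vartheta$. Here $\omega\in C_c^\infty(0,\infty)$ is fixed with $\int\omega\sin\vartheta\ne0$, and $s=o(1)$.
\end{proof}

\begin{theorem}\label{thm:upper}
There are $\phi_h\in\mathcal A_h$, converging uniformly to $\phi_0$, such that $\limsup h^{-5/3}E_h(\phi_h)$ is at most the value stated in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
We work near one crease. In this proof $c$ is a fixed profile from Lemma~\ref{lem:compact}, and $V,G,B,S$ belong to it. Both $V$ and $G$ have compact support.

Let $\lambda$ be the cycloid for the interval $(-h,l+h)$, and let $d(x)$ be the distance to the ends of this interval. Then $\lambda$ is comparable to $d^{2/3}$, and $|\lambda^{(i)}|\le C_id^{2/3-i}$. Following \cite{V2}, put
\begin{equation}\label{eq:ansatz}
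u=-\lambda\lambda'G(t),\qquad v=\lambda V(t),\qquad r=\lambda c(t),\qquad t=Y/\lambda .
\end{equation}
From \eqref{eq:G} we have
\[
2V'=1-|c'|^2,\qquad G-tG'=\tfrac12|c-tc'|^2,\qquad G'=V-tV'+(c-tc')\cdot c'.
\]
These identities give
\begin{equation}\label{eq:exact}
g_{22}=0,\qquad g_{12}=0,\qquad g_{11}=-\lambda\lambda''G=G/\lambda .
\end{equation}

In NL we must also include the component $r_3=\e u$, which adds $\frac12\e^2\lambda'^2G'^2$ to $g_{22}$. To cancel this, we add $\e^2\lambda\lambda'^2\tilde c(t)$ to $(r_1,r_2)$, where
\[
\tilde c\,'=-\tfrac12G'^2c'+\omega n,\qquad\omega\in C_c^\infty(\R).
\]
The normal $n$ takes two independent values. So we can choose $\omega$ with $\int\tilde c\,'=0$, and then take $\tilde c$ of compact support. After this correction, $g_{22}=\frac12\e^4\lambda'^4|\tilde c\,'|^2$.

Let $\phi^*$ be the resulting configuration, continued by $\phi_0$. It differs from $\phi_0$ only in a region $|y|\le Ch^{1/3}d^{2/3}$. For small $h$, the parts of $\Omega$ occupied by these regions are disjoint for different creases. The convex set $\Omega$ contains a rhombus with the crease as a diagonal, and at each tip it has a supporting line transverse to the crease. Hence the region meets $\partial\Omega$ only within $O(h)$ of the tips, and $d\ge h/C$ on its intersection with $\overline\Omega$.

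There $\eta=\e d^{-1/3}$ is bounded. The leading part of $r-c_0$, the component $r_3$, and the correction have sizes $d^{2/3}$, $\eta d^{2/3}$ and $\eta^2d^{2/3}$. Each derivative in $x$ costs a factor $d^{-1}$, and each derivative in $Y$ a factor $d^{-2/3}$. It follows that the quantities
\[
g_{11}-\frac G\lambda,\quad \frac{g_{12}}\e,\quad \frac{g_{22}}{\e^2},\quad r_{YY}-\frac{c''}\lambda,\quad \e r_{xY},\quad \e^2r_{xx}
\]
are all $O(\e/d)$. The integrals of their squares are at most $C\e^2\int_{h/C}^\infty d^{-4/3}\,\mathrm dd=O(\e)$. Therefore
\[
I\le(B+S)\int_{-h}^{l+h}\frac{dx}\lambda+o(1)=(4\pi^2l)^{1/3}(B+S)+o(1).
\]

It remains to fit the frame. The gradient of $\phi^*$ is bounded. Within $O(h)$ of the tips, $|\phi^*-\phi_0|\le Ch$ and $|\nabla^2\phi^*|\le C/h$. Let $\chi$ be a cutoff that equals $1$ within $Kh$ of the tips and vanishes beyond $2Kh$, and put
\[
\phi_h=\phi^*+\chi\,(\phi_0*\rho_h-\phi^*)+\beta_h .
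\]
For large $K$, this equals $\phi_0*\rho_h+\beta_h$ near $\partial\Omega$. The difference $\phi_h-\phi^*$ satisfies \eqref{eq:beta}, so
\[
E_h(\phi_h)^{1/2}\le E_h(\phi^*)^{1/2}+Ch\bigl(\log\tfrac1h\bigr)^{1/2}.
\]
The last term is $o(h^{5/6})$. Lemma~\ref{lem:compact} and a diagonal argument finish the proof.
\end{proof}

The two models agree for small angles.

\begin{proposition}
$\alpha^{-7/3}J(\alpha)\to J_0$ as $\alpha\to0$.
\end{proposition}

\begin{proof}
For an NL profile, put $\hat b(t)=\alpha^{-2/3}b(\alpha^{-1/3}t)$. Then
\[
B+S=2\alpha^{7/3}\int_0^\infty|\hat b''|^2+\Gamma[\hat b]^2 .
\]
Let $c$ be an FvK profile from Lemma~\ref{lem:compact}, and fix $\omega\in C_c^\infty(0,\infty)$ with $\int c'\omega\ne0$. The angle $\vartheta(t)=\alpha\,(c'+s\omega)(\alpha^{1/3}t)$ defines an NL profile for a suitable $s=O(\alpha^2)$. For this profile $(\hat b_\parallel,\hat b_\perp)\to(0,c-c_0)$ in $C^2$, with supports in a fixed compact set. Hence $\limsup\alpha^{-7/3}J(\alpha)\le J_0$.

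For the optimal NL profiles, $\hat b$ is therefore bounded in $X$. It satisfies
\[
\hat b_\parallel'=-\frac\alpha2|\hat b'|^2,\qquad
\hat b_\perp'(0)=-\frac{\sin\alpha}\alpha,\qquad
\int_0^\infty|\hat b'|^2=2\,\frac{\tan\alpha}\alpha\,\hat b_\perp(0).
\]
By Lemma~\ref{lem:X}, every weak limit of $\hat b_\perp$ defines an FvK profile. Lower semicontinuity gives the reverse inequality.
\end{proof}

\section{Structure of the minimal ridge}\label{sec:structure}

The two integrals in \eqref{eq:remainder} determine the shape of every configuration with nearly minimal energy. Here $\lambda$ is the cycloid \eqref{eq:cycloid}, and $c$ is the optimal profile.

\begin{theorem}\label{thm:structure}
Let $\phi_h\in\mathcal A_h$ satisfy $E_h(\phi_h)\le\inf_{\mathcal A_h}E_h+o(h^{5/3})$. Fix a crease and a small $\ell_0>0$, and put $t=Y/\lambda(x)$. Then the following hold as $h\to0$.
\begin{enumerate}
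\item $r(x,Y)\to\lambda(x)\,c(t)$ uniformly on compact subsets of $(0,l)\times\R$.
\item Extend $r_{YY}$ and $g_{11}$ by zero outside the rescaled region $\Omega\cap\{|y|<\ell_0\}$. Then
\[
r_{YY}\to\frac{c''(t)}{\lambda(x)},\qquad g_{11}\to\frac{G(t)}{\lambda(x)}\qquad\text{in }L^2(\R^2),
\]
where the limits are taken to be zero for $x\notin(0,l)$. The remaining terms of $I$ tend to zero.
\item The ratio of the total bending energy to the total stretching energy tends to $5$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main}, and Theorem~\ref{thm:lower} at every crease. It follows that $I\to(4\pi^2l)^{1/3}J$ at each crease, and that the energy outside these regions is $o(h^{5/3})$.

Let $P\subset(0,l)\times\R$ be a compact rectangle. For small $\delta$, and then small $h$, we have $\zeta=1$ on $P$, and the function $\lambda$ of Sec.~\ref{sec:lower} agrees there with the cycloid. By \eqref{eq:remainder} and \eqref{eq:coercive},
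\[
\limsup_{h\to0}\iint_P|r-\lambda c(t)|^2+\Bigl(g_{11}-\frac{G(t)}\lambda\Bigr)^2\le C_P\,\delta^{1/3},
\]
with $C_P$ independent of $\delta$. So the left side is zero.

Consequently $r_{YY}$ and $g_{11}$ converge weakly on $(0,l)\times\R$ to the limits in (2). The squared norms of these limits are $B\int dx/\lambda$ and $S\int dx/\lambda$. Their sum is $\lim I$. This forces strong convergence, and it forces all other contributions to $I$ to vanish. This proves (2), and (3) follows from $B=5S$.

For (1), recall that $u$ vanishes on the vertical sides of $D$. Hence $\int|r_x|^2dx=2\int g_{11}\,dx$ on almost every horizontal line in $D$. On $P$, the maps $r$ are therefore bounded in $H^1_xL^2_Y\cap L^2_xH^2_Y$. This space embeds in $C_xH^1_Y$ \cite[Ch.~1, Thm.~3.1]{LM}, and in $C^{1/2}_xL^2_Y$. By the inequality $\|\cdot\|_{L^\infty}^2\le C\|\cdot\|_{L^2}\|\cdot\|_{H^1}$ in the variable $Y$, the maps are equicontinuous on $P$. Their convergence in $L^2(P)$ is thus uniform.
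\end{proof}

\begin{remark}
By (1), the sag of the ridge is
\[
\phi_3(x,0)=\bigl(z(0)\lambda(x)+o(1)\bigr)h^{1/3}
\]
in NL, locally uniformly in $(0,l)$, with $z(0)>0$. In FvK the same formula holds for $w(x,0)$, with an extra factor $\alpha^{2/3}$. By (2), $\int|r_{YY}|^2dY\to B/\lambda(x)$ in $L^1(0,l)$. The reciprocal of this integral is, up to normalization, the width used in \cite{V2}. Thus the limiting width and sag are both multiples of $\lambda$, and they vanish like the power $2/3$ of the distance to a tip.
\end{remark}

\section{Discussion}\label{sec:discussion}

It was observed in \cite{V2} that a ridge can be pinched at an interior point without changing the order of its energy. For this reason, scaling bounds alone give no lower bound on the width or the sag. Theorem~\ref{thm:structure} shows that the sharp constant does exclude pinching.

The same paper proposed a one dimensional functional of the width as a description of the limiting energy. By \eqref{eq:exact}, the energy of the ansatz \eqref{eq:ansatz} with a general width is, to leading order,
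\[
\int_0^l S\lambda^3(\lambda'')^2+\frac B\lambda\,dx .
\]
This has the proposed form, except that the term $\lambda(\lambda')^4$ is absent. Our results show that the cycloid and the optimal profile are asymptotically optimal among all configurations, self-similar or not. Since $Q$ acts on each component separately, the same proof shows that letting the sheet move in $\R^n$ with $n>3$ does not lower the limiting energy.

The frame is used in an essential way. Lemma~\ref{lem:identity} needs both ends of the crease to be held at their natural distance. We prove nothing here about creases that end at interior vertices, or about sheets that are confined without a frame. We have also not derived the constant from three dimensional elasticity, and we know no closed form for $J_0$ or $J(\alpha)$.

\begin{thebibliography}{99}

\bibitem{BK} P.~Bella and R.~V. Kohn, \emph{Wrinkles as the result of compressive stresses in an annular thin film}, Comm. Pure Appl. Math. \textbf{67} (2014), 693--747.

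\bibitem{BKN} J.~Brandman, R.~V. Kohn, and H.-M. Nguyen, \emph{Energy scaling laws for conically constrained thin elastic sheets}, J. Elasticity \textbf{113} (2013), 251--264.

\bibitem{CD} S.~Conti and P.~Dondl, \emph{A logarithmic lower bound for clamped conical sheets}, arXiv:2612.00263.

\bibitem{CM} S.~Conti and F.~Maggi, \emph{Confining thin elastic sheets and folding paper}, Arch. Ration. Mech. Anal. \textbf{187} (2008), 1--48.

\bibitem{GO} P.~Gladbach and H.~Olbermann, \emph{Connecting disclinations by ridges}, arXiv:2405.10097.

\bibitem{LM} J.-L. Lions and E.~Magenes, \emph{Non-homogeneous boundary value problems and applications}, Vol.~I, Springer, 1972.

\bibitem{Lob} A.~E. Lobkovsky, \emph{Boundary layer analysis of the ridge singularity in a thin plate}, Phys. Rev. E \textbf{53} (1996), 3750.

\bibitem{science} A.~Lobkovsky, S.~Gentges, H.~Li, D.~Morse, and T.~A. Witten, \emph{Scaling properties of stretching ridges in a crumpled elastic sheet}, Science \textbf{270} (1995), 1482.

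\bibitem{LW} A.~E. Lobkovsky and T.~A. Witten, \emph{Properties of ridges in elastic membranes}, Phys. Rev. E \textbf{55} (1997), 1577.

\bibitem{MO} S.~M\"uller and H.~Olbermann, \emph{Conical singularities in thin elastic sheets}, Calc. Var. Partial Differential Equations \textbf{49} (2014), 1177--1186.

\bibitem{Tob} I.~Tobasco, \emph{Curvature-driven wrinkling of thin elastic shells}, Arch. Ration. Mech. Anal. \textbf{239} (2021), 1211--1325.

\bibitem{V1} S.~C. Venkataramani, \emph{Lower bounds for the energy in a crumpled elastic sheet---a minimal ridge}, Nonlinearity \textbf{17} (2004), 301--312.

\bibitem{V2} S.~C. Venkataramani, \emph{The energy of crumpled sheets in F\"oppl--von K\'arm\'an plate theory}, arXiv:math/0309412.

\bibitem{WL} T.~A. Witten and H.~Li, \emph{Asymptotic shape of a fullerene ball}, Europhys. Lett. \textbf{23} (1993), 51--55.

\end{thebibliography}

\end{document}
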